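# Uniqueness for the planar Euler equations with one-signed bounded vorticity in convex domains and polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Euler equations with bounded initial vorticity of one sign have a unique global Yudovich solution in every bounded convex domain and in every polygon, with arbitrary obtuse and reentrant corners. The result extends to Lipschitz domains of finite total curvature, under a Dini condition at exact right angles. Nothing is assumed about the vorticity near the boundary. In polygons we also prove short-time uniqueness for an open dense set of bounded vorticities of arbitrary sign. The starting point is the boundary Harnack principle of Bieniek, Burdzy and Finch, which compares a solution of Poisson's equation with a harmonic function.

## 1. Introduction

Let $\Omega\subset\mathbb R^2\simeq\mathbb C$ be a bounded Lipschitz Jordan domain, and let $J(v_1,v_2)=(v_2,-v_1)$. A *Yudovich solution* on $[0,T]$ with initial vorticity $\omega_0$ is a function $\omega\in L^\infty((0,T)\times\Omega)$ such that
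$$\iint\omega\,(\partial_tf+u\cdot\nabla f)\,dx\,dt+\int\omega_0f(0,\cdot)\,dx=0\qquad\text{for all }f\in C_c^1([0,T)\times\Omega).\tag{1.1}$$
Here $u=J\nabla\psi$, and $\psi(t)\in H^1_0(\Omega)$ solves $-\Delta\psi=\omega$. We always use the representative of $\omega$ that is weak-$*$ continuous in time.

Yudovich [Y] proved existence and uniqueness in smooth domains. Existence holds in very general domains [GL]. At a corner of angle greater than $\pi/2$, however, the velocity is typically not log-Lipschitz, and at a reentrant corner it is typically unbounded. Uniqueness in such domains is posed as an open problem in [HZ1, HZ2, AN1, AN2].

### Previous results

See also the recent account in [G].

* **Arbitrary bounded vorticity.** Uniqueness is known for piecewise smooth domains whose corners have angles at most $\pi/2$, by Bardos–Di Plinio–Temam [BDT], Lacave–Miot–Wang [LMW] and Di Plinio–Temam [DT]. Agrawal and Nahmod [AN2] proved it for a class containing the $C^{1,\alpha}$ domains with $\alpha>1/2$ and the convex $C^{1,\alpha}$ domains. Their class excludes corners.
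* **Vorticity constant near the singular part of the boundary.** Larger corners and general convex domains are treated by Lacave [L], Lacave–Zlatoš [LZ] and Han–Zlatoš [HZ1, HZ2]. In particular, [HZ2] allows arbitrary angles. It proves uniqueness among nonnegative solutions when $\omega_0\ge0$ is constant near $\partial\Omega$.
* **Non-constant vorticity at an obtuse corner.** Agrawal and Nahmod [AN1] proved uniqueness in an infinite wedge of angle in $(\pi/2,\pi)$, for $\omega_0\ge0$ supported on one side of the bisector. The vorticity then moves away from the corner. As they note, their argument does not give global uniqueness in a bounded domain, even with one corner.

### New results

Suppose that the tangent angle of $\partial\Omega$ has bounded variation. Its derivative is the curvature measure $\mathsf k=\mathsf k^+-\mathsf k^-$, and the interior angle at $x$ is $\pi-\mathsf k\{x\}\in(0,2\pi)$. Call $\Omega$ *admissible* if, in addition,
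$$\int_{\partial\Omega}\big|\log|x-x_0|\big|\,d\mathsf k^-(x)<\infty\quad\text{at each corner $x_0$ of angle exactly }\pi/2.\tag{1.2}$$
Every bounded convex domain is admissible. So is every piecewise $C^{1,1}$ Jordan domain with angles in $(0,2\pi)$. An admissible domain may have a dense set of reentrant corners.

**Theorem 1.** *Let $\Omega$ be admissible, and let $\omega_0\in L^\infty(\Omega)$ satisfy $\omega_0\ge0$ or $\omega_0\le0$. For every $T>0$ there is exactly one Yudovich solution on $[0,T]$ with initial vorticity $\omega_0$.*

Competing solutions are not assumed to have a sign or to be Lagrangian. The theorem is new already for general smooth positive $\omega_0$ in a regular pentagon or an L-shaped domain.

In polygons the sign condition can be localized. For a vertex $x_j$ of angle $\vartheta_j>\pi/2$, let $\mathcal P_j$ be a positive harmonic function vanishing on $\partial\Omega\setminus\{x_j\}$. It is unique up to a constant factor, and it is integrable. Put
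$$c_j(t)=\int_\Omega\mathcal P_j\,\omega(t)\,dx.$$
The sign of this continuous function gives the direction of the flow past $x_j$.

**Theorem 2.** *Let $\omega$ be a Yudovich solution on $[0,T]$ in a polygon. Suppose that $c_j$ does not take both signs when $\pi/2<\vartheta_j<\pi$, and does not vanish when $\vartheta_j>\pi$. Then $\omega$ is the only Yudovich solution on $[0,T]$ with its initial vorticity.*

*In particular, short-time uniqueness holds for every $\omega_0$ outside a finite union of closed hyperplanes of $L^\infty(\Omega)$.*

We do not settle global uniqueness for all sign-changing data, or uniqueness in all Lipschitz domains.

### The idea

To study a Fleming–Viot particle system, Bieniek, Burdzy and Finch [BBF, Theorem 3.1] compared the solution of $-\Delta g=1$, $g|_{\partial\Omega}=0$, with a positive harmonic function vanishing on the boundary. In the plane the two are comparable when the Lipschitz constant is less than $1$, which is the right-angle threshold. Their proof sums the Green potential over dyadic shells. The result was obtained independently in [AAC].

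The function $g$ is the stream function of constant vorticity. We apply the same comparison and shell summation to the stream function $\psi$ of a Yudovich solution. We write $\psi=hQ$, where $h$ is a fixed function comparable near the boundary to the Green function, and we estimate the quotient $Q$ *and its derivatives*. Up to tolerable errors, the fluid then moves along the fixed level curves of $h$, always in the same direction.

This lets us absorb the singular strain in a weight that increases along those curves. For convex corners, the weight is compatible with elliptic estimates in the range of angles covered by [BBF]. Corners of angle at most $\pi/2$ need no weight. Corners of angle at least $3\pi/2$ also need an anisotropic norm.

The proof ends with a Holmgren-type duality argument and a large-parameter limit in the spirit of [Y]. Lower bounds for the stream function of positive vorticity were used in [L, HZ2], and time-dependent weights in [AN1].

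Constants $C,c>0$ may depend on the domain and on the solutions considered. They never depend on $t\in[0,T]$, on the points $z,w$, or on the parameter $\lambda$ introduced below.

## 2. Boundary Harnack estimates in conformal coordinates

Let $\Psi:\mathbb D\to\Omega$ be a Riemann map, and rescale so that $|\Psi'(0)|=1$. Let $\mu$ be the pullback of $\mathsf k/\pi$ to $\partial\mathbb D$. Its total mass is $2$ and its atoms lie in $(-1,1)$. The generalized Schwarz–Christoffel formula ([P, Theorem 3.15], integrated by parts) states that
$$\rho:=|\Psi'|^2=\rho_+\rho_-,\qquad\rho_\pm(z)=\exp\Big(\mp2\int\log|z-\zeta|\,d\mu^\pm(\zeta)\Big).$$
Thus $\rho_+\ge c$, $\rho_-\le C$ and $\rho_\pm(0)=1$. The formula also defines $\rho_-$ on $\partial\mathbb D$, where it is positive almost everywhere.

Call $a\in\partial\mathbb D$ *sharp* if $\mu\{a\}\ge\frac12$, and *wide* if $\mu\{a\}\le-\frac12$. These finitely many points correspond to angles at most $\pi/2$ and at least $3\pi/2$, respectively. Put
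$$h(z)=1-|z|^2,\qquad D=|1-z\bar w|,\qquad K_\sigma(z)=\int\frac{d\sigma(\zeta)}{|z-\zeta|},\qquad K=K_{|\mu|}.$$
Then $D^2=|z-w|^2+h(z)h(w)$ and $h(z),h(w)\le2D$. Moreover,
$$1\le K\le C/h,\qquad|\nabla\log\rho|\le2K.$$
We repeatedly sum the following elementary bound over dyadic $r$ with $h(z)/4\le r\le2$:
$$\int_{\{r<D\le2r\}}h(w)^{1-\alpha}\,dw\le C_\alpha r^{3-\alpha}\qquad(\alpha<2).\tag{2.1}$$

Since $\log(1+x)\le x$,
$$\rho_-(w)\le e^{2K(z)|z-w|}\rho_-(z)\qquad(w\in\overline{\mathbb D}).\tag{2.2}$$
We also have $|z-\zeta|/|w-\zeta|\le4D/h(w)$. Hence, if $\sigma$ is a finite positive measure with $2\sigma(B(w,r_0))\le\alpha$, then
$$\exp\Big(2\int\log\frac{|z-\zeta|}{|w-\zeta|}\,d\sigma\Big)\le C_{\sigma,r_0,\alpha}\Big(\frac D{h(w)}\Big)^\alpha.\tag{2.3}$$
By compactness, we can fix $p\in(1,2)$ and $r_0>0$ such that $2\mu^+(B(w,r_0))<p$ for all $w\in\overline{\mathbb D}$. Then
$$\rho_+(w)\le C\rho_+(z)\,(D/h(w))^p.\tag{2.4}$$
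If $a$ is sharp and $m=\mu\{a\}$, applying (2.3) to $\mu^+-m\delta_a$ gives
$$\rho_+(w)\le C\rho_+(z)\Big(\frac{|z-a|}{|w-a|}\Big)^{2m}\Big(\frac D{h(w)}\Big)^{p-2m}\qquad\text{for $w$ near $a$}.\tag{2.5}$$
Note that $0<p-2m<1$. Taking $z=0$ in (2.3), we get for any $a\in\partial\mathbb D$
$$\rho\le Ch^{-\alpha}\text{ near }a\qquad\text{whenever }\alpha>2\mu^+\{a\}.\tag{2.6}$$
In particular $|\Psi'|\le Ch^{-p/2}$, so $\Psi$ is Hölder continuous. Therefore (1.2) implies
$$\rho_-(a)>0\qquad\text{if }\mu\{a\}=\tfrac12.\tag{2.7}$$

Define
$$H(z)=\int_{\mathbb D}\frac{h(w)\rho(w)}{D^2}\,dw.$$
This function is comparable to $(g\circ\Psi)/h$, so part (b) below is a local form of the principle of [BBF].

**Lemma 3.**

(a) $H\le C\rho_+$.

(b) $H$ *is bounded near every boundary point that is not sharp.*

(c) *Near a sharp point $a$ we have $H\le C|z-a|^{1-p}$.*

(d) *Near a sharp point $a$, if $|z-a|K(z)\le N$, then $H\le C_N\,\rho\,|z-a|\log(e/h)$.*

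*Proof.* For (a), use (2.4) and (2.1). The shell of size $r$ contributes at most $C\rho_+(z)r$.

In the other parts, the points $w$ outside a fixed neighborhood of $a$ contribute $O(1)$, since $\rho\in L^1$.

For (b), use (2.6) with $\alpha<1$. The shell of size $r$ contributes at most $Cr^{1-\alpha}$, and these terms form a convergent geometric series.

For (c), let $m=\mu\{a\}$. By (2.5) with $z=0$, the integrand is at most $C|w-a|^{-2m}|z-w|^{-1-p+2m}$. Its integral is at most $C|z-a|^{1-p}$.

For (d), put $r=|z-a|$. We claim that
$$\rho_-(w)\le C_N\,\rho_-(z)\max(1,|w-a|/r)^{2m-1}\qquad(w\in\mathbb D).\tag{2.8}$$
If $m=\frac12$, then $\rho_-(z)\ge e^{-2N}\rho_-(a)>0$ by (2.2) and (2.7), which suffices. If $m>\frac12$, choose a disc $B$ centered at $a$ with $2\mu^-(B)\le2m-1$. For $\zeta\in B$ use
$$\frac{|w-\zeta|}{|z-\zeta|}\le\Big(1+\frac{|w-z|}r\Big)\Big(1+\frac r{|z-\zeta|}\Big).$$
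For $\zeta\notin B$ the ratio is bounded. Thus $\rho_-(w)/\rho_-(z)\le Ce^{2N}(1+|w-z|/r)^{2m-1}$, which proves (2.8).

Taking $w=0$ in (2.8) and using $\rho_+(z)\ge cr^{-2m}$, we get $r\rho(z)\ge c_N$. Now (2.5) and (2.8) give
$$\frac{H(z)}{r\rho(z)}\le C_N+C_N\int_{\mathbb D}\frac{\max(1,r/|w-a|)^{2m-1}}{|w-a|\,|w-z|}\,dw.$$
The region $|w-a|<r/2$ contributes $O(1)$, because $m<1$. The rest contributes $O(\log(e/r))$, and $r\ge h(z)/2$. ∎

## 3. The quotient and its derivatives

Fix a Yudovich solution. From now on $\omega$ and $\psi$ denote the pullbacks to $\mathbb D$. They satisfy $-\Delta\psi=\rho\omega$ and, weakly,
$$\partial_t(\rho\omega)+\operatorname{div}(\omega J\nabla\psi)=0.$$
Put $\ell=|z-w|/D$ and $s=1-\ell^2=h(z)h(w)/D^2$. The Green function of the disc is $sF(s)$, where
$$F(s)=\frac1{4\pi s}\log\frac1{1-s}\ \ge\ \frac1{4\pi}.$$
For $\lambda\ge1$ let $\varepsilon=e^{-\lambda}$ and $F_\lambda(s)=F((1-\varepsilon^2)s)$. Define a regularization of $\psi/h$ by
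$$Q(t,z)=\int k(z,w)\rho(w)\omega(t,w)\,dw,\qquad k=\frac{h(w)}{D^2}F_\lambda(s).$$
All $z$-derivatives of $Q$ are continuous on $[0,T]\times\mathbb D$. Set
$$L=\lambda+\log(1/h),\qquad q=2Q/\rho,\qquad\Gamma=|\nabla Q|+h|\nabla^2Q|.$$

Direct differentiation gives $|\nabla_zs|=2\ell h(w)/D^2$ and $|\nabla_z^2s|\le CD^{-2}$. Also $|F^{(j)}(s)|\le C(1-s)^{-j}$ for $j=1,2$, and $1-(1-\varepsilon^2)s\ge\max(\ell^2,\varepsilon^2)$. It follows that
$$k+D|\nabla_zk|\le\frac{Ch(w)}{D^2\ell},\qquad|\nabla_z^2k|\le\frac{Ch(w)}{D^4(\ell^2+\varepsilon^2)}.\tag{3.1}$$
The same bounds give $|F-F_\lambda|+\ell^2|F'-F_\lambda'|\le C(\varepsilon/\ell)^{1/2}$. Hence
$$|\nabla_z(sF)|\le\frac{Ch(w)}{D^2\ell},\qquad|\nabla_z(sF-sF_\lambda)|\le\frac{C\varepsilon^{1/2}h(w)}{D^2\ell^{3/2}}.$$

The set $\{w:\ell\le\frac12\}$ is a disc of radius comparable to $h(z)$. On it, $D\asymp h(w)\asymp h(z)$ and $\rho(w)\asymp\rho(z)$. Integrating separately over this disc and its complement, we obtain
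$$|Q|+|\nabla\psi|\le CH,\qquad|\nabla(\psi-hQ)|\le Ce^{-\lambda/2}H,\tag{3.2}$$
$$\Gamma\le C\lambda\rho+C\int\frac{h(w)\rho(w)|\omega(t,w)|}{D^3}\,dw.\tag{3.3}$$

Let $N\ge1$. Where $D\le N/K(z)$, (2.2) and (2.4) give $\rho(w)\le C_N\rho(z)(D/h(w))^p$. Each dyadic shell in that region contributes at most $C_N\rho(z)$ to (3.3), and there are at most $CL$ shells. Thus
$$\Gamma\le C_N\,\rho L+C\int_{\{D>N/K(z)\}}\frac{h(w)\rho(w)|\omega(t,w)|}{D^3}\,dw,\tag{3.4}$$
with $C$ independent of $N$. Taking $N=1$ and using (2.6) and (2.1), we find
$$\Gamma\le C(\rho L+K^\alpha)\text{ near }a\qquad\text{if }2\mu^+\{a\}<\alpha<1.\tag{3.5}$$

**Definition.** A function $\mathcal E$ of $(t,z,\lambda)$ is *negligible* if for every $\eta>0$ there is $C_\eta$ such that
$$|\mathcal E|\le\eta|q|K+C_\eta L.$$
Below, $\mathcal E$ denotes a nonnegative negligible function that may change from line to line.

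**Lemma 4.** *The following functions are negligible:*

(i) $|q|K^\alpha$ *for* $0\le\alpha<1$;

(ii) $|q|/|z-a|$ *for each sharp point* $a$;

(iii) $|q|\int_{\partial\mathbb D}\rho_-(\zeta)|z-\zeta|^{-1}|d\zeta|$;

(iv) $\Gamma/\rho$, *provided that* $\omega\ge0$.

*Proof.* By (3.2), Lemma 3(a), and (2.2) with $w=0$,
$$|q|\le C/\rho_-\le Ce^{2K}.$$
So $|q|K^\alpha$ is bounded where $K$ is bounded, and is at most $\eta|q|K$ where $K$ is large. This proves (i).

For (ii), the required bound is immediate where $|z-a|K\ge1/\eta$. At the remaining points, use Lemma 3(d) near $a$ and (i) away from $a$.

For (iii), split the integral at $|z-\zeta|=1/K$. By (2.2), it is at most $C\rho_-(z)L+C(1+\log K)$. Now use $|q|\rho_-\le C$ and (i).

For (iv), positivity gives $\int h\rho\omega D^{-2}dw\le4\pi Q$. So (3.4) yields $\Gamma/\rho\le C_NL+CqK/N$. Take $N$ large. ∎

## 4. A weight that increases along the flow

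Let $\nu_0$ be obtained from $|\mu|$ by two changes:

* delete the atoms at sharp points;
* at each wide point, replace the atom of mass $\kappa\in[\frac12,1)$ by one of mass $(4\kappa-1)/6$.

Every atom of $\nu_0$ has mass less than $\frac12$. Fix $\delta>0$ so small that $\nu=\nu_0+\delta|\mu|$ has all atoms less than $\frac12$, and has atoms less than $\gamma:=(2-p)/2$ at sharp points. Let $\partial_\theta=iz\cdot\nabla$ be the angular derivative.

**Lemma 5.** *If $\omega\ge0$, there are $b\in[0,\frac12)$ and $U\in C^\infty(\mathbb D)$, independent of $t$ and $\lambda$, such that*
$$|U(z)-U(w)|\le b\log\frac{D^2}{h(z)h(w)}+C,\qquad|\nabla U|\le C/h,\tag{4.1}$$
$$e^{-U}H\in L^2(\mathbb D),\tag{4.2}$$
$$q\,\partial_\theta U\ge|q|K_{\nu_0}+\delta|q|K-\mathcal E.\tag{4.3}$$

*Proof.* Partition the circle into finitely many arcs $I$ whose endpoints are not atoms of $|\mu|$. Take them so short that $\nu(I)<\frac12$, and $\nu(I)<\gamma$ if $I$ contains a sharp point.

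Cut each $I$ at a median of $\nu$, so that the two open subarcs each have mass at most $\nu(I)/2$. On each subarc, let $\nu'$ be the constant multiple of $\rho_-|d\zeta|$ with mass $\nu(I)/2$. Let $M$ be the primitive of $\nu-\nu'$ that vanishes at the endpoints of the arcs $I$. Then $|M|\le\nu(I)/2$ almost everywhere on $I$. Define
$$U(z)=\int_{\partial\mathbb D}\frac{M(\zeta)}{|z-\zeta|}\,|d\zeta|,\qquad b=2\|M\|_\infty<\tfrac12.\tag{4.4}$$
This is a convolution in the angle, so $\partial_\theta U=K_\nu-K_{\nu'}$. Since $q\ge0$, Lemma 4(iii) gives (4.3).

The gradient bound follows from $\int|z-\zeta|^{-2}|d\zeta|=2\pi/h$. To estimate $U(z)-U(w)$, first consider $|z-\zeta|>2D$. There the two kernels differ by at most $2D|z-\zeta|^{-2}$, whose integral over that set is bounded. On the remaining set both $|z-\zeta|$ and $|w-\zeta|$ are at most $3D$. We use
$$\int_{|z-\zeta|\le3D}\frac{|d\zeta|}{|z-\zeta|}\le2\log\frac D{h(z)}+C$$
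and the same bound for $w$. This bound holds because $|z-\zeta|\ge\max(h(z)/2,|\sin\vartheta|)$ when the angle $\vartheta$ between $z$ and $\zeta$ is at most $\pi/2$, and $|z-\zeta|\ge1$ otherwise. This proves (4.1).

Taking $w=0$ gives $e^{2|U|}\le Ch^{-2b}$, which is integrable. By Lemma 3(b), it remains to check (4.2) near a sharp point $a$. There $|M|\le\gamma/2$, so $|U|\le\gamma\log(1/h)+C$. By Lemma 3(c),
$$e^{-2U}H^2\le Ch^{p-2}|z-a|^{2-2p},$$
which is integrable because $1<p<2$. ∎

The next two sections prove the following criterion, which assumes no sign.

**Proposition 6.** *Let $\omega$ be a Yudovich solution on $[0,T]$ in an admissible domain. Assume that:*

(A) $\Gamma/\rho$ *is negligible;*

(B) $|Q|\ge c$ *near each wide point;*

(C) *there are $b$ and $U$ as in the conclusion of Lemma 5.*

*Then $\omega$ is the only Yudovich solution on $[0,T]$ with its initial vorticity.*

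## 5. The transport estimate

Assume (A), (B) and (C). The regularized velocity in the disc is
$$V=\rho^{-1}J\nabla(hQ)=q\,iz+R,\qquad R=h\rho^{-1}J\nabla Q.$$
Write $\mathcal T=\partial_t+V\cdot\nabla$ and $E=|q|+\Gamma/\rho$. Then $E$ is negligible, $\operatorname{div}(\rho V)=0$, and
$$|R|\le hE,\qquad\partial_jV=-q\,(\partial_j\log\rho)\,iz+O(E).\tag{5.1}$$

### An anisotropic norm at wide points

Let $a$ be wide, and put $\kappa=-\mu\{a\}$ and $\alpha=(1-\kappa)/4$. Set $\Lambda=1/(\rho|z-a|)$. In a sufficiently small neighborhood $B_a\subset\{|z|>\frac12\}$ of $a$,
$$c\le|Q|\le C,\qquad\Lambda\asymp\frac{|q|}{|z-a|}\le2|q|K,\qquad\Gamma\le C(\rho L+K^\alpha),\qquad\Lambda\le CK^{1+2\kappa+\alpha}.\tag{5.2}$$
The first three statements follow from (B), Lemma 3(b), (3.5) and $|z-a|^{-1}\le2K$. For the last, choose a disc $B$ centered at $a$ with $\mu^-(B)\le\kappa+\alpha/2$. Near $a$, Jensen's inequality gives
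$$\frac1\rho\le C\exp\Big(2\int_B\log\frac1{|z-\zeta|}\,d\mu^-\Big)\le CK^{2\kappa+\alpha}.$$

Take the sets $B_a$ disjoint, and put $\Lambda=0$ outside them. Let $\chi\in C^\infty(\overline{\mathbb D};[0,1])$ be supported in their union and equal to $1$ near each wide point. Define
$$\beta=(1+\Lambda/L)^{-\chi/3},\qquad|P|_\beta^2=\beta^{-1}P_\theta^2+\beta P_r^2,$$
where $P_\theta,P_r$ are the components of a vector $P$ in the orthonormal polar frame. Outside $\operatorname{supp}\chi$ this is the Euclidean norm.

In $B_a$, (5.2) gives $K^\alpha/\beta\le CK^{(2+\kappa)/3}$, and therefore
$$E/\beta\le CL^{2/3}(L+\Lambda)^{1/3}+C|q|K^{(2+\kappa)/3}.$$
By Young's inequality, $\Lambda\le C|q|K$, and Lemma 4(i), we conclude that
$$E/\beta\ \text{ is negligible.}\tag{5.3}$$

**Lemma 7.** *Suppose that $f$ and $\nabla f$ are $C^1$ and that $\mathcal Tf=\phi$. Put $P=\rho^{-1/2}\nabla f$ and $S=\rho^{-1/2}\nabla\phi$. Then*
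$$\tfrac12\mathcal T|P|_\beta^2\ge-(|q|K_{\nu_0}+\mathcal E)|P|_\beta^2-|P|_\beta|S|_\beta,$$
*where $\mathcal E$ does not depend on $f$.*

*Proof.* Differentiating the equation and using (5.1), we get
$$\mathcal TP=S+q\,(iz\cdot P)\nabla\log\rho-\tfrac q2(\partial_\theta\log\rho)P+O(E|P|).\tag{5.4}$$

*Outside $\operatorname{supp}\chi$.* For planar vectors $x,y$,
$$\big|(x\cdot P)(y\cdot P)-\tfrac12(x\cdot y)|P|^2\big|\le\tfrac12|x||y||P|^2.$$
So the lemma holds with $K$ in place of $K_{\nu_0}$. The difference $|q|(K-K_{\nu_0})$ is negligible here. Indeed, sharp atoms are handled by Lemma 4(ii), and wide atoms are at a positive distance, so Lemma 4(i) applies.

*In $B_a$.* The polar frame rotates at rate $O(E)$, so (5.4) becomes
$$\begin{aligned}\mathcal TP_\theta&=S_\theta+\tfrac q2(\partial_\theta\log\rho)P_\theta+O(E|P|),\\ \mathcal TP_r&=S_r-\tfrac q2(\partial_\theta\log\rho)P_r+q|z|(\partial_r\log\rho)P_\theta+O(E|P|).\end{aligned}$$
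Since $|\nabla\log\beta|\le C/h$, we also have $\mathcal T\log\beta=q\,\partial_\theta\log\beta+O(E)$. Put $X=\beta^{-1/2}P_\theta$ and $Y=\beta^{1/2}P_r$. Then
$$\tfrac12\mathcal T|P|_\beta^2=\langle P,S\rangle_\beta+q\,v\cdot(X^2-Y^2,\,2XY)+O(E/\beta)|P|_\beta^2,$$
where
$$v=\tfrac12\big(\partial_\theta\log(\rho/\beta),\ \beta|z|\partial_r\log\rho\big).$$
The vector $(X^2-Y^2,2XY)$ has length $|P|_\beta^2$. By (5.3), it suffices to show that $|q||v|\le|q|K_{\nu_0}+\mathcal E$.

Write $\rho=|z-a|^{2\kappa}\rho_a$. Then $|\nabla\log\rho_a|\le2K'$, where $K'=K-\kappa/|z-a|$. Put $\tau=\frac\chi3\frac\Lambda{L+\Lambda}\in[0,\frac13]$. Since $\partial_\theta L=0$,
$$\partial_\theta\log(\rho/\beta)=(1-\tau)\,\partial_\theta\log\rho_a+\big(2\kappa-\tau(2\kappa+1)\big)\partial_\theta\log|z-a|+O(1+\log K).$$
The last term comes from differentiating $\chi$. The terms involving $\rho_a$ contribute to $v$ a vector of length at most $K'$. Hence
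$$|v|\le K'+\frac{4\kappa-1}{6|z-a|}+C\,\frac{(\frac13-\tau)+\beta}{|z-a|}+C(1+\log K).$$
Multiply by $|q|$. As before, the first two terms give at most $|q|K_{\nu_0}+\mathcal E$. The last term is negligible.

For the third term, where $\chi=1$ we have $\frac13-\tau=\beta^3/3\le\beta$. Its contribution is then at most $C\beta\Lambda\le CL^{1/3}\Lambda^{2/3}$, which is negligible. Where $\chi\ne1$, the distance $|z-a|$ is bounded below, and Lemma 4(i) applies. ∎

**Lemma 8.** *There are $A\ge1$ and $t_0\in(0,T]$, independent of $\lambda$, with $b+At_0<\frac12$ and the following property. Put*
$$\Phi(t,z)=U(z)+AtL(z),$$
*and let $\|\cdot\|$ be the norm of $L^2((0,t_0)\times\mathbb D)$. For each $\phi\in C_c^\infty((0,t_0)\times\mathbb D)$ there is $f\in C_c^1([0,t_0)\times\mathbb D)$ with $\mathcal Tf=\phi$ and*
$$\|e^\Phi\nabla f\|\le\frac C\lambda\|e^\Phi\nabla\phi\|.\tag{5.5}$$

*Proof.* By (4.1), (4.3) and (5.1),
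$$\mathcal TL=O(E),\qquad\mathcal TU\ge|q|K_{\nu_0}+\delta|q|K-\mathcal E.\tag{5.6}$$
Hence $\mathcal T(L-U)\le CL$ and $\mathcal T(L+U)\ge-CL$. Also $|U|\le L/2+C$. By Gronwall's inequality, trajectories of $V$ starting in a compact subset of $\mathbb D$ remain in a compact subset, both forward and backward in time.

Let $Z(t';t,z)$ be the flow of $V$, and define
$$f(t,z)=-\int_t^{t_0}\phi(t',Z(t';t,z))\,dt'.$$
Then $\mathcal Tf=\phi$, and $f$ has compact support in $[0,t_0)\times\mathbb D$. Both $f$ and $\nabla f$ are $C^1$.

For $At\le1$, Lemma 7 and (5.6) give
$$\tfrac12\mathcal T\big(e^{2\Phi}|P|_\beta^2\big)\ge e^{2\Phi}\Big[(AL+\delta|q|K-\mathcal E)|P|_\beta^2-|P|_\beta|S|_\beta\Big],$$
with $\mathcal E$ independent of $A$. Choose $A$ so that $\mathcal E\le\frac\delta2|q|K+(A-1)L$. Then choose $t_0$ with $b+At_0<\frac12$. The coefficient of $|P|_\beta^2$ is now at least
$$\Sigma:=L+\tfrac\delta2|q|K.$$
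Integrate against $\rho\,dz\,dt$. The left side has nonpositive integral, because $\operatorname{div}(\rho V)=0$ and $f(t_0)=0$. By the Cauchy–Schwarz inequality,
$$\iint\Sigma\,e^{2\Phi}|P|_\beta^2\,\rho\le\iint\Sigma^{-1}e^{2\Phi}|S|_\beta^2\,\rho.$$
Finally, $\rho|P|_\beta^2\ge\beta|\nabla f|^2$ and $\rho|S|_\beta^2\le\beta^{-1}|\nabla\phi|^2$, while
$$\Sigma\beta\ge c(L+\Lambda)\beta\ge cL\ge c\lambda.$$
This proves (5.5). ∎

## 6. Duality

For a vector field $\mathbf g\in L^2(\mathbb D)$, let $\Pi\mathbf g=\nabla\phi$, where $\phi\in H_0^1(\mathbb D)$ solves $\Delta\phi=\operatorname{div}\mathbf g$. The next lemma is a standard type of weighted estimate. We prove it by a Schur test, as in [FR].

**Lemma 9.** *For $0\le t\le t_0$ and $\mathbf g\in C_c^\infty(\mathbb D)$,*
$$\|e^{\Phi(t)}\Pi\mathbf g\|_{L^2(\mathbb D)}\le C\|e^{\Phi(t)}\mathbf g\|_{L^2(\mathbb D)}.$$

*Proof.* Let $b'=b+At_0<\frac12$. By (4.1) and $h(z),h(w)\le2D$,
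$$e^{|\Phi(t,z)-\Phi(t,w)|}\le C\Big(\frac{D^2}{h(z)h(w)}\Big)^{b'}.\tag{6.1}$$
Cover $\mathbb D$ by discs $B_j=B(z_j,h(z_j)/8)$ whose doubles have bounded overlap. On $2B_j$ the weight is constant up to a bounded factor. Since $\Pi$ is an orthogonal projection,
$$\sum_j\int_{B_j}e^{2\Phi}|\Pi(\mathbf 1_{2B_j}\mathbf g)|^2\le C\int e^{2\Phi}|\mathbf g|^2.$$

Off the diagonal, the kernel of $\Pi$ is a mixed second derivative of the Green function, so it is $O(|z-w|^{-2})$. For $z\in B_j$ and $w\notin2B_j$ we have $|z-w|\ge cD$. By (6.1), it remains to bound on $L^2$ the operator with symmetric kernel
$$\mathcal K(z,w)=D^{2b'-2}(h(z)h(w))^{-b'}.$$
Summing (2.1) with $\alpha=\frac32+b'<2$ gives
$$\int\mathcal K(z,w)h(w)^{-1/2}dw\le Ch(z)^{-b'}\sum_{r\ge h(z)/4}r^{b'-1/2}\le Ch(z)^{-1/2}.$$
Schur's test completes the proof. ∎

*Proof of Proposition 6.* Let $\tilde\omega$ be another Yudovich solution with the same initial vorticity. Put $\xi=\tilde\omega-\omega$ and $\varphi=\tilde\psi-\psi$, so that $-\Delta\varphi=\rho\xi$. By (3.2) and (4.2),
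$$I_\lambda:=\|e^{-\Phi}\nabla\varphi\|\le C\|e^{-U}H\|<\infty.$$

Take $\phi$ and $f$ as in Lemma 8. Subtracting the two weak formulations, tested with $f$, gives
$$\iint\nabla\varphi\cdot\nabla\phi=\iint\rho\xi\,\mathcal Tf=-\iint\big(\tilde\omega J\nabla\varphi+\xi J\nabla(\psi-hQ)\big)\cdot\nabla f.$$
By (3.2), (4.2) and (5.5),
$$\Big|\iint\nabla\varphi\cdot\nabla\phi\Big|\le\frac C\lambda\big(I_\lambda+e^{-\lambda/2}\big)\|e^\Phi\nabla\phi\|.\tag{6.2}$$

This extends to functions $\phi$ that are compactly supported in time, smooth up to $\partial\mathbb D$, and zero there. Indeed, cutting $\phi$ off near $\partial\mathbb D$ gives gradients that converge boundedly and pointwise, and $e^{2\Phi}$ is integrable for fixed $\lambda$.

Given a vector field $\mathbf g\in C_c^\infty((0,t_0)\times\mathbb D)$, apply (6.2) with $\nabla\phi=\Pi\mathbf g$. Since $\varphi(t)\in H_0^1$, the left side equals $|\iint\nabla\varphi\cdot\mathbf g|$. Lemma 9 and duality give
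$$I_\lambda\le\frac C\lambda\big(I_\lambda+e^{-\lambda/2}\big).$$
Thus $I_\lambda\le e^{-\lambda/2}$ for large $\lambda$. For a compact set $\mathcal C\subset\mathbb D$, it follows that
$$\|\nabla\varphi\|_{L^2((0,t_0)\times\mathcal C)}\le C_{\mathcal C}\,e^{(At_0-1/2)\lambda}\longrightarrow0\qquad(\lambda\to\infty).$$
So $\tilde\omega=\omega$ on $[0,t_0]$, including at $t_0$ by weak-$*$ continuity. The constants in (A), (B) and (C) are uniform on $[0,T]$. We can therefore restart at $t_0,2t_0,\dots$ with the same time step. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

By reflection we may assume $\omega_0\ge0$. We first recall the standard construction of a nonnegative solution that conserves $\int_\Omega\omega$ (compare [GL]).

Let $\omega_n$ be the solution given by [Y] in the smooth domain $\Omega_n=\Psi((1-\frac1n)\mathbb D)$, with data $\omega_0|_{\Omega_n}$, extended by zero. Then
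$$0\le\omega_n\le\|\omega_0\|_\infty,\qquad\int\omega_n(t)=\int_{\Omega_n}\omega_0.$$
The stream functions are bounded in $C^{1,1/2}_{\rm loc}(\Omega)$, uniformly in $n$ and $t$. By the equation and the Arzelà–Ascoli theorem, a subsequence of $\omega_n(t)$ converges weak-$*$ for every $t$ to some $\omega(t)$. The Green functions of $\Omega_n$ increase to that of $\Omega$. So for each $t$ the velocities converge locally uniformly to the velocity of $\omega(t)$. Hence $\omega$ satisfies (1.1), is nonnegative, and has $\int_\Omega\omega(t)=\int_\Omega\omega_0$.

For this solution, (A) is Lemma 4(iv) and (C) is Lemma 5. If $\omega_0\not\equiv0$, then in disc coordinates
$$Q(t,z)\ge\frac1{16\pi}\int_{\mathbb D}h\rho\,\omega(t)\ge c>0.$$
The second inequality holds because $\omega$ is bounded, so at least half of its conserved mass lies in a fixed compact set. Thus (B) holds, and Proposition 6 applies.

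If $\omega_0\equiv0$, then $V=0$. Sections 5 and 6 then apply with $\chi=0$ and $\Lambda=0$, and (B) is not needed. ∎

### Proof of Theorem 2

Here $\mu=\sum m_j\delta_{a_j}$ with $m_j=1-\vartheta_j/\pi$. For each non-sharp $a_j$, normalize $\mathcal P_j$ so that
$$c_j(t)=\int k(a_j,w)\rho(w)\omega(t,w)\,dw,\qquad k(a_j,w)=\frac{h(w)}{4\pi|w-a_j|^2}.$$
Choose $s_j\in\{\pm1\}$ with $s_jc_j\ge0$ on $[0,T]$.

Let $\alpha_j=2m_j$ if $m_j>0$, and $\alpha_j=\frac12$ if $m_j<0$. Then $0<\alpha_j<1$ and $\rho(w)\le C|w-a_j|^{-\alpha_j}$ near $a_j$. By (3.1), $k\le C|z-w|^{-1}$ and $|\nabla_zk|\le C|z-w|^{-2}$. Use the first bound where $|w-a_j|\le2|z-a_j|$, and the second elsewhere. This gives
$$|Q(t,z)-c_j(t)|\le C|z-a_j|^{1-\alpha_j}\qquad\text{near }a_j.\tag{7.1}$$

*Condition (B).* By (7.1), $s_jQ\ge c>0$ near every reentrant $a_j$.

*Condition (A).* Near a reentrant point, (3.5) and the preceding bound give $\Gamma/\rho\le CL+C|q|K^{1/2}$. Away from these points $\rho_-\ge c$, so (3.3), (2.4) and (2.1) give $\Gamma\le C\rho L$. Hence $\Gamma/\rho$ is negligible.

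*Condition (C).* Write $\nu_j=\nu\{a_j\}<\frac12$. Let $M=0$ near each sharp point. At every other $a_j$, let $M=-s_j\nu_j/2$ on a short arc just before $a_j$, and $M=s_j\nu_j/2$ on a short arc just after it. Interpolate linearly on the remaining arcs, and define $U$ and $b$ by (4.4). Properties (4.1) and (4.2) follow as in Lemma 5.

The absolutely continuous part of $dM$ vanishes near every $a_j$, so its density is at most $C\rho_-$ in absolute value. By Lemma 4(ii) and (iii),
$$q\,\partial_\theta U\ge|q|K_\nu-\sum_{a_j\text{ not sharp}}\nu_j\,\frac{|q|-s_jq}{|z-a_j|}-\mathcal E.$$
Each term of the sum is negligible away from $a_j$, by Lemma 4(i). It vanishes near $a_j$ if that corner is reentrant. If the corner is obtuse, then (7.1) and $s_jc_j\ge0$ give
$$|Q|-s_jQ\le2|Q-c_j|\le C|z-a_j|^{1-2m_j}\le C\rho\,|z-a_j|,$$
so the term is bounded near $a_j$. This proves (4.3), and Proposition 6 gives uniqueness.

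Finally, if every $c_j(0)$ is nonzero, the hypothesis holds for a short time by continuity. Each condition $c_j(0)=0$ defines a closed hyperplane of $L^\infty(\Omega)$. ∎
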